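\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}

\title{Sum Complexes, Multiparty Protocols\\ and Arithmetic Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite abelian group $G$, a \emph{cylinder product} on $G^{k+1}$ is a product of $k+1$ functions, each of which ignores one coordinate. We prove that the mean of every cylinder product is approximated by its mean over the top faces of a sum complex, provided that the defining set is a sum of $k$ sets of small Fourier bias. The $k$ sets may also be replaced by arbitrary expanders. This settles two problems.

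First, we give an explicit generator that $\eps$-fools all $c$-bit number-on-the-forehead protocols with $k+1$ players and $\ell$ bits per player, with seed length
\[
k\ell+O\big(2^k(c+\log(1/\eps))\big).
\]
For fixed $k$ this is optimal up to the constant in the second term. Second, every abelian group of order $n$ has an arithmetic expander of size $O_{k,\eps}(\log^k n)$ for progressions of length $k+1$. The earlier bounds were powers of $n$, and the new bound is sharp for vector spaces over a fixed prime field with more than $k$ elements.
\end{abstract}

\section{Introduction}
\label{s:intro}

Fix $k\geq 1$ and an abelian group $G$ with $n$ elements. A \emph{cylinder product} is a function $F=f_0f_1\cdots f_k$ on $G^{k+1}$ in which the factor $f_i:G^{k+1}\to\C$ does not depend on the coordinate $x_i$. For a nonempty multiset $A\subset G$, the $(k+1)$-partite \emph{sum complex} $Y_{A,k}$ has as its top faces the tuples $(x_0,\ldots,x_k)$ with $x_0+\cdots+x_k\in A$, counted with multiplicity. The \emph{bias} of $A$ is
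\[
\beta(A)=\max_{\chi\neq 1}\Big|\E_{a\in A}\chi(a)\Big|,
\]
where $\chi$ runs over the nontrivial characters of $G$. We ask when the mean of every bounded cylinder product over the top faces of $Y_{A,k}$ is close to its mean over $G^{k+1}$. For $k=1$, small bias suffices, by the expander mixing lemma.

\medskip\noindent
{\bf Example:} For $k=2$ it does not suffice. Let $p$ be an odd prime, $G=\F_p^\ell$, $Q(a)=\sum_i a_i^2$ and $A=Q^{-1}(0)$. Gauss sums give $\beta(A)=O_p(p^{-\ell/2})$. No monomial of $Q(x_0+x_1+x_2)$ involves all three vectors, so $F=\exp(2\pi i\,Q(x_0+x_1+x_2)/p)$ is a cylinder product. It equals $1$ on every triangle of $Y_{A,2}$, while its mean over $G^3$ has modulus $p^{-\ell/2}$.

\medskip
Sum complexes, in their non-partite form, were introduced by Linial, Meshulam and Rosenthal \cite{LMR}. Beit-Aharon and Meshulam \cite{BM} showed that their spectral gap in dimension $k-1$ is at least $(1-k\beta(A))|A|$, so that $O(\log n)$ random elements make it almost optimal. Their argument concerns a \emph{sum} of $k+1$ functions that each ignore a coordinate. When the square of such a sum is averaged over the faces, the condition $\sum x_i\in A$ affects the cross terms only through Fourier coefficients of $A$. We apply this mechanism to \emph{products}. The example shows that one use of it is not enough. We therefore take $A=S_1+\cdots+S_k$, and spend the bias of one summand on each factor that we remove. The resulting estimate, Theorem \ref{t:main}, has two applications.

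The first concerns the number-on-the-forehead model of Chandra, Furst and Lipton \cite{CFL}. There are players $P_0,\ldots,P_k$ and inputs $x_0,\ldots,x_k\in\{0,1\}^\ell$, and $P_i$ sees every input except $x_i$. In a \emph{$c$-bit protocol} the players broadcast at most $c$ bits in total, and the transcript determines whether they accept. A map $\{0,1\}^s\to(\{0,1\}^\ell)^{k+1}$ \emph{$\eps$-fools} the protocol if the acceptance probabilities on its output and on a uniform input differ by at most $\eps$.

Pseudorandom generators for this model go back to Babai, Nisan and Szegedy \cite{BNS}. A union bound shows that for fixed $k$ the seed length $k\ell+O(c+\log(1/\eps))$ is attainable non-explicitly. For two players, Impagliazzo, Nisan and Wigderson \cite{INW} attained it explicitly with an expander. For three or more players, the explicit generators we know of append values of a hard function to the seed \cite{BNS,KKLMO}. They save only a fraction of the $\ell$ bits that can be saved, and this fraction decays exponentially with $k$. We close the gap for every fixed number of players.

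\begin{theorem}
\label{t:nof}
Let $k,\ell\geq 1$, $c\geq 2$ and $0<\eps\leq 1/4$.
\\
(i) There is a generator, computable in time polynomial in its seed length, that $\eps$-fools all $c$-bit protocols and has seed length
\[
s\leq k\ell+C\,2^k\big(c+\log(1/\eps)\big),
\]
where $C$ is an absolute constant.
\\
(ii) Every generator that $\eps$-fools all $c$-bit protocols has
\[
s\geq k\ell+\min\big\{\ell,\ \max\{c,\,2\log_2(1/\eps)\}\big\}-10.
\]
\end{theorem}

The second application concerns arithmetic progressions. For a multiset $D\subset G$ and functions $g_0,\ldots,g_k:G\to\C$, let
\[
\Lambda_D(g_0,\ldots,g_k)=\E_{d\in D}\ \E_{x\in G}\ g_0(x)g_1(x+d)\cdots g_k(x+kd).
\]
Following Bri\"et and Rao \cite{BR}, call $D$ a \emph{$(k,\eps)$-arithmetic expander} if for all $g_0,\ldots,g_k$
\begin{equation}
\label{e:ae}
|\Lambda_D(g_0,\ldots,g_k)-\Lambda_G(g_0,\ldots,g_k)|\leq\eps\prod_{i=0}^k\|g_i\|_{k+1},
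\end{equation}
the norms being taken in the uniform probability measure. In particular, for every set of density $\alpha$, the differences in $D$ determine its density of $(k+1)$-term progressions to within $\eps\alpha$. The condition in \cite{BR} is stated for real functions and the symmetrized form, and is implied by (\ref{e:ae}).

For $k=1$, condition (\ref{e:ae}) says that $\beta(D)\leq\eps$, and the Alon--Roichman theorem \cite{AR} provides such a $D$ of size $O_\eps(\log n)$. For longer progressions the known bounds were exponentially far apart.

\begin{theorem}[\cite{BR}]
\label{t:br}
Let $p\geq 3$ be prime, $k=p-1$ and $G=\F_p^\ell$. For small fixed $\eps>0$, the least size of an arithmetic expander in the sense of \cite{BR} lies between $\Omega_p(\ell^{k})$ and $n^{1-1/p+o(1)}$.
\end{theorem}

The upper bound comes from a random $D$. Later work on random differences \cite{BG,BC} lowers the exponent for bounded functions, but the bounds remain powers of $n$. We show that the lower bound in Theorem \ref{t:br} is the correct order of magnitude.

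\begin{theorem}
\label{t:ap}
Let $k\geq 1$ and $0<\eps<1$.
\\
(i) Every abelian group of order $n$ has a $(k,\eps)$-arithmetic expander $D$ with
\[
|D|\leq (10/\eps)^{(k+1)2^k}\,(5\log 4n)^k.
\]
(ii) If $p>k$ is prime and $\eps<\frac{p-k}{p-1}$, then every $(k,\eps)$-arithmetic expander in $\F_p^\ell$ has at least $\binom{\ell+k-1}{k}$ elements.
\end{theorem}

\noindent
{\bf Remarks:}
\\
1. The idea of defeating obstructions of degree $k$ by adding several small-bias sets is due to Bogdanov and Viola \cite{BV}, and was developed by Lovett \cite{L} and Viola \cite{V}. Viola proved that $k$ summands fool polynomials of degree $k$ over $\F_2$. For such a polynomial $P$, the function $(-1)^{P(x_0+\cdots+x_k)}$ is a cylinder product, so Theorem \ref{t:main} extends his theorem. Removing one factor at a time by the Cauchy--Schwarz inequality is the method of \cite{BNS}.
\\
2. Theorem \ref{t:ap}(ii) is the polynomial argument of \cite{BR}; see also \cite{Alt}. We include it to cover all $k<p$.
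\\
3. The differences in Theorem \ref{t:ap}(i) work equally well for corners, and indeed for any $k+1$ commuting actions of $G$ (Proposition \ref{p:act}).

\medskip
Section \ref{s:perm} collects the facts we need about norms and expanding families of permutations. Section \ref{s:cyl} contains the estimate for cylinder products. Theorems \ref{t:nof} and \ref{t:ap} are deduced from it in Sections \ref{s:nof} and \ref{s:ap}, and Section \ref{s:con} lists some questions that remain.

\section{Permutation Families and their Norms}
\label{s:perm}

All functions are complex valued, and $\log$ is the natural logarithm. For a function $f$ on a finite set we write $\|f\|_p=(\E|f|^p)^{1/p}$ and $\|f\|_\infty=\max|f|$. H\"older's inequality states that $\|\prod_i f_i\|_r\leq\prod_i\|f_i\|_{p_i}$ whenever $\sum_i 1/p_i=1/r$.

We also use the multilinear Riesz--Thorin theorem (see \cite[Section 4.4]{BL}). Let $B$ be a multilinear form satisfying
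\[
|B(f_0,\ldots,f_k)|\leq M_0\prod_i\|f_i\|_{q_i}
\qquad\text{and}\qquad
|B(f_0,\ldots,f_k)|\leq M_1\prod_i\|f_i\|_{p_i},
\]
with all exponents in $[1,\infty]$. If $0\leq\theta\leq 1$ and $1/r_i=(1-\theta)/q_i+\theta/p_i$, then
\begin{equation}
\label{e:rt}
|B(f_0,\ldots,f_k)|\leq M_0^{1-\theta}M_1^{\theta}\prod_i\|f_i\|_{r_i}.
\end{equation}

A \emph{permutation family} $\Pi$ is a nonempty finite multiset of permutations of the set $G$. Its averaging operator is
\[
M_\Pi g(u)=\E_{\pi\in\Pi}g(\pi(u)).
\]
Let $\lambda(\Pi)$ be the least $\lambda$ such that $\|M_\Pi g-\E g\|_2\leq\lambda\|g\|_2$ for all $g$. Let $\Pi^L$ be the family of all compositions of $L$ members of $\Pi$. For a multiset $S\subset G$, let $\Pi_S$ be the family of translations $u\mapsto u+s$ with $s\in S$.

\begin{claim}
\label{c:basic}
$~$\\
(i) $\|M_\Pi g\|_2\leq\|g\|_2$ for all $g$.\\
(ii) $\lambda(\Pi^L)\leq\lambda(\Pi)^L$.\\
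(iii) $\lambda(\Pi_S)=\beta(S)$.
\end{claim}

\begin{proof}
The operator $M_\Pi$ is an average of isometries, which gives (i). It preserves the constants and the space of functions of mean zero, and $\lambda(\Pi)$ is its norm on that space. Since $M_{\Pi^L}=M_\Pi^L$, part (ii) follows. For (iii), the characters form an orthonormal basis, and $M_{\Pi_S}\chi=(\E_{s\in S}\chi(s))\chi$.
\end{proof}

We need two standard sources of families with small $\lambda$. The first is the abelian case of \cite{AR}, which is also the probabilistic step in \cite{BM}.

\begin{proposition}
\label{p:exist}
Let $0<\lambda\leq 1$.
\\
(i) There is a multiset $S\subset G$ with $\beta(S)\leq\lambda$ and $|S|\leq 5\lambda^{-2}\log 4n$.
\\
(ii) If $G=\Z_m\times\Z_m$, there is a family $\Pi$ with $\lambda(\Pi)\leq\lambda$ whose members are indexed by $\{0,1\}^b$, where $b=O(\log(2/\lambda))$. Each member can be evaluated in time polynomial in $b$ and $\log m$.
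\end{proposition}

\begin{proof}
(i) Let $S$ consist of $N=\lceil 4\lambda^{-2}\log 4n\rceil$ independent uniform elements. For $\chi\neq1$, Hoeffding's inequality applied to the real and imaginary parts gives
\[
\Pr\Big[\big|\E_{s\in S}\chi(s)\big|>\lambda\Big]\leq 4\exp(-N\lambda^2/4)\leq 1/n.
\]
There are only $n-1$ such characters, so some $S$ has $\beta(S)\leq\lambda$.

(ii) Gabber and Galil \cite{GG} (see \cite[Theorem 8.2]{HLW}) give a family of eight explicit affine permutations of $\Z_m\times\Z_m$ with $\lambda\leq 5\sqrt2/8<1$. Take its $L$-th power with $L=O(\log(2/\lambda))$, apply Claim \ref{c:basic}(ii), and put $b=3L$.
\end{proof}

\section{Cylinder Products and Spectral Gaps}
\label{s:cyl}

Let $\Pi_1,\ldots,\Pi_k$ be permutation families on $G$, and let $z\in G$. Choose $u_1,\ldots,u_k\in G$ and $\pi_j\in\Pi_j$ uniformly and independently, and let $X_k^z$ be the distribution of
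\begin{equation}
\label{e:sample}
(x_0,x_1,\ldots,x_k)=\big(z-u_1-\cdots-u_k,\ \pi_1(u_1),\ \ldots,\ \pi_k(u_k)\big).
\end{equation}
If $\Pi_j=\Pi_{S_j}$ for all $j$, then $X_k^0$ is the uniform distribution on the top faces of $Y_{A,k}$, where $A$ is the multiset $S_1+\cdots+S_k$ of size $\prod_j|S_j|$. In general, $X_k^z$ is a twisted version of this sum complex.

Throughout the section, $f_i$ denotes a function that does not depend on $x_i$. Define the error form
\[
B_k^z(f_0,\ldots,f_k)=\E_{x\sim X_k^z}\ \prod_{i=0}^k f_i(x)\ -\ \E_{x\in G^{k+1}}\ \prod_{i=0}^k f_i(x).
\]
Our aim is the following estimate.

\begin{theorem}
\label{t:main}
Let $0<\delta<1$, and suppose that
\begin{equation}
\label{e:hyp}
\lambda(\Pi_j)\leq(\delta/5)^{2^{k-j}}\qquad\text{for }1\leq j\leq k.
\end{equation}
Then for all $z$ and all $f_0,\ldots,f_k$,
\begin{align}
|B_k^z(f_0,\ldots,f_k)|&\leq\delta\prod_{i=0}^k\|f_i\|_\infty, \label{e:sup}\\
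|B_k^z(f_0,\ldots,f_k)|&\leq 2\delta^{2/(k+1)}\prod_{i=0}^k\|f_i\|_{k+1}. \label{e:lp}
\end{align}
\end{theorem}

We prove this by combining a crude bound that holds for all H\"older exponents (Claim \ref{c:marg}) with a recursion that holds for one particular choice of them (Proposition \ref{p:rec}).

\begin{claim}
\label{c:marg}
Any $k$ of the coordinates of $x\sim X_k^z$ are jointly uniform on $G^k$. Consequently, if $q_i\in[1,\infty]$ and $\sum_i1/q_i=1$, then
\[
|B_k^z(f_0,\ldots,f_k)|\leq 2\prod_{i=0}^k\|f_i\|_{q_i}.
\]
\end{claim}

\begin{proof}
Fix $\pi_1,\ldots,\pi_k$. Then (\ref{e:sample}) is a uniformly chosen solution of
\[
x_0+\pi_1^{-1}(x_1)+\cdots+\pi_k^{-1}(x_k)=z.
\]
Any values of $k$ of the coordinates extend to exactly one solution, which proves the first statement. It follows that $f_i$ has the same distribution under $X_k^z$ as under the uniform measure. Now apply H\"older's inequality to each of the two terms of $B_k^z$.
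\end{proof}

For $j\geq 0$ define exponents
\[
p_{j,0}=2^j,\qquad p_{j,i}=2^{j+1-i}\quad(1\leq i\leq j).
\]
For $j\geq 1$ they satisfy
\begin{equation}
\label{e:exp}
p_{j,j}=2,\qquad p_{j,i}=2p_{j-1,i}\quad(i<j),\qquad \sum_{i<j}\frac{1}{p_{j,i}}=\frac12 .
\end{equation}
For $0\leq j\leq k$, let $X_j^z$ and $B_j^z$ be defined on $G^{j+1}$ from the families $\Pi_1,\ldots,\Pi_j$. Let $\eta_j$ be the least constant such that
\[
|B_j^z(f_0,\ldots,f_j)|\leq\eta_j\prod_{i=0}^j\|f_i\|_{p_{j,i}}
\]
for all $z$ and all $f_0,\ldots,f_j$. When $j=0$ the single factor $f_0$ is constant, so $\eta_0=0$. The heart of the proof is the next inequality.

\begin{proposition}
\label{p:rec}
For $1\leq j\leq k$,
\[
\eta_j^2\leq\lambda(\Pi_j)^2+4\eta_{j-1}.
\]
\end{proposition}

\begin{proof}
Write $p_i=p_{j,i}$ and $M=M_{\Pi_j}$, and normalize so that $\|f_i\|_{p_i}=1$ for all $i$. Write a point of $G^{j+1}$ as $(y,v)$, where $y=(x_0,\ldots,x_{j-1})$ and $v=x_j$. The last factor $f_j$ is a function of $y$ alone. Let
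\[
\Phi(y,v)=\prod_{i<j}f_i(y,v),\qquad
\Delta(y,u)=\E_{\pi\in\Pi_j}\Phi(y,\pi(u))-\E_{v\in G}\Phi(y,v).
\]

Condition on $u_j=u$ in (\ref{e:sample}). Then $y$ has distribution $X_{j-1}^{z-u}$, and $v=\pi_j(u)$ is independent of $y$. Without the conditioning, $y$ is uniform on $G^j$ by Claim \ref{c:marg}. Hence
\[
\E_{u\in G}\ \E_{y\sim X_{j-1}^{z-u}}\ f_j(y)\E_{v\in G}\Phi(y,v)=\E_{x\in G^{j+1}}\prod_{i=0}^jf_i(x),
\]
and therefore
\[
B_j^z(f_0,\ldots,f_j)=\E_{u\in G}\ \E_{y\sim X_{j-1}^{z-u}}\ f_j(y)\Delta(y,u).
\]
Since $y$ is uniform and $\|f_j\|_2=1$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{e:cs}
|B_j^z(f_0,\ldots,f_j)|^2\leq\E_{u\in G}\ \E_{y\sim X_{j-1}^{z-u}}|\Delta(y,u)|^2.
\end{equation}

We next replace $X_{j-1}^{z-u}$ by the uniform distribution. Fix $u$, and put
\[
c_u(v)=\Pr_{\pi\in\Pi_j}[\pi(u)=v]-\frac1n .
\]
Then $\Delta(y,u)=\sum_v c_u(v)\Phi(y,v)$. Expanding the square,
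\begin{equation}
\label{e:square}
|\Delta(y,u)|^2=\sum_{v,v'\in G}c_u(v)c_u(v')\prod_{i<j}f_i(y,v)\overline{f_i(y,v')}.
\end{equation}
For fixed $v$ and $v'$, the last product is a cylinder product in $y$ with only $j$ factors. By (\ref{e:exp}) and H\"older's inequality, its $i$-th factor satisfies
\[
\big\|f_i(\cdot,v)\overline{f_i(\cdot,v')}\big\|_{p_{j-1,i}}\leq\|f_i(\cdot,v)\|_{p_i}\,\|f_i(\cdot,v')\|_{p_i}.
\]
Let $N(v)=\prod_{i<j}\|f_i(\cdot,v)\|_{p_i}$. Applying the definition of $\eta_{j-1}$ to each term of (\ref{e:square}), we get
\begin{equation}
\label{e:swap}
\E_{y\sim X_{j-1}^{z-u}}|\Delta(y,u)|^2\leq\E_{y\in G^j}|\Delta(y,u)|^2+\eta_{j-1}\Big(\sum_v|c_u(v)|N(v)\Big)^2.
\end{equation}

It remains to average the two terms on the right over $u$. For each $y$, the function $\Delta(y,\cdot)$ equals $M\Phi(y,\cdot)-\E\Phi(y,\cdot)$. Moreover $\|\Phi\|_2\leq 1$ by (\ref{e:exp}) and H\"older's inequality. Thus
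\begin{equation}
\label{e:first}
\E_{y\in G^j}\ \E_{u\in G}|\Delta(y,u)|^2\leq\lambda(\Pi_j)^2\|\Phi\|_2^2\leq\lambda(\Pi_j)^2.
\end{equation}
For the second term, H\"older's inequality in the variable $v$ gives
\[
\|N\|_2\leq\prod_{i<j}\Big(\E_{v\in G}\|f_i(\cdot,v)\|_{p_i}^{p_i}\Big)^{1/p_i}=1.
\]
Since $\sum_v|c_u(v)|N(v)\leq MN(u)+\E N$, Claim \ref{c:basic}(i) yields
\begin{equation}
\label{e:second}
\E_{u\in G}\Big(\sum_v|c_u(v)|N(v)\Big)^2\leq\big(\|MN\|_2+\E N\big)^2\leq 4.
\end{equation}
The proposition follows from (\ref{e:cs}), (\ref{e:swap}), (\ref{e:first}) and (\ref{e:second}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\delta_j=5(\delta/5)^{2^{k-j}}$, so that $\delta_k=\delta$ and $\delta_{j-1}=\delta_j^2/5$. Hypothesis (\ref{e:hyp}) reads $\lambda(\Pi_j)\leq\delta_j/5$. We have $\eta_0=0\leq\delta_0$. If $\eta_{j-1}\leq\delta_{j-1}$, then Proposition \ref{p:rec} gives
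\[
\eta_j^2\leq\frac{\delta_j^2}{25}+\frac{4\delta_j^2}{5}\leq\delta_j^2.
\]
Hence $\eta_k\leq\delta$, which implies (\ref{e:sup}).

For $k=1$ we have $p_{1,0}=p_{1,1}=2$, so (\ref{e:lp}) follows as well. For $k\geq2$, let $\theta=2/(k+1)$ and define $q_i$ by
\[
\frac{1-\theta}{q_i}+\frac{\theta}{p_{k,i}}=\frac1{k+1}.
\]
Since $p_{k,i}\geq 2$, each $1/q_i$ is nonnegative. Since $\sum_i1/p_{k,i}=1$, also $\sum_i1/q_i=1$. By Claim \ref{c:marg} we may apply (\ref{e:rt}) with $M_0=2$ and $M_1=\delta$, and this gives (\ref{e:lp}).
\end{proof}

\section{Proof of Theorem \ref{t:nof}}
\label{s:nof}

Suppose first that $\ell$ is even, and identify $\{0,1\}^\ell$ with $G=\Z_m\times\Z_m$, where $m=2^{\ell/2}$. Let $\delta=\eps2^{-c}$, and use Proposition \ref{p:exist}(ii) to choose families $\Pi_j$ satisfying (\ref{e:hyp}). The seed consists of $u_1,\ldots,u_k$ and the indices of $\pi_1,\ldots,\pi_k$. The output is (\ref{e:sample}) with $z=0$. It is computable in polynomial time, and the seed length is
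\[
k\ell+\sum_{j=1}^kO\big(2^{k-j}\log(5/\delta)\big)=k\ell+O\big(2^k(c+\log(1/\eps))\big).
\]

Consider a $c$-bit protocol and one of its transcripts $\tau$. Let $f_i(x)=1$ if every bit attributed to $P_i$ in $\tau$ is the bit that $P_i$ would send, given $(x_j)_{j\neq i}$ and the preceding bits of $\tau$. Let $f_i(x)=0$ otherwise. The input $x$ produces $\tau$ exactly when $\prod_if_i(x)=1$. By (\ref{e:sup}), the probabilities of $\tau$ under the generator and under the uniform distribution differ by at most $\delta$. There are at most $2^c$ transcripts, so the total error is at most $\eps$.

If $\ell$ is odd, choose the last bit of each $x_i$ uniformly and independently, and use the generator above for the other $\ell-1$ bits. Every fixing of the last bits leaves a $c$-bit protocol. This costs one extra seed bit and completes the proof of part (i). Part (ii) is contained in the following proposition.

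\begin{proposition}
\label{p:lower}
Let $c\geq2$ and $\eps\leq1/4$. If a generator with seed length $k\ell+r$ $\eps$-fools all $c$-bit protocols, then
\[
r\geq\min\{\ell,c\}-4\qquad\text{and}\qquad r\geq\min\{\ell,\,2\log_2(1/\eps)\}-10.
\]
\end{proposition}

\begin{proof}
For $y=(x_1,\ldots,x_k)$, let $L(y)$ be the set of $x_0$ such that $(x_0,y)$ is an output of the generator. Player $P_0$ knows $L(y)$, and $\E_y|L(y)|\leq2^r$ for uniform $y$. If $r<0$, the test $L(y)\neq\emptyset$ has advantage at least $1/2$. Hence $r\geq0$.

Suppose that $r+5\leq\min\{\ell,c\}$. Let $P_1$ broadcast the first $r+4$ bits of $x_0$. Then $P_0$ accepts if $|L(y)|>2^{r+2}$, or if some element of $L(y)$ begins with these bits. Every output of the generator is accepted. A uniform input is accepted with probability at most $\frac14+\frac14$. This contradiction proves the first bound.

For the second, note that $|L(y)|\leq2^{r+1}$ has probability at least $1/2$ for uniform $y$. Since $P_0$ can test this event, it has probability at least $1/4$ under the generator. Let $\mu_y$ be the conditional law of $x_0$ given $y$ under the generator, with $\mu_y=0$ if $L(y)$ is empty. For $w:\{0,1\}^\ell\to\{\pm1\}$, put
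\[
a_w(y)=\sum_{x_0}\mu_y(x_0)w(x_0).
\]
Consider the protocol in which $P_1$ broadcasts $w(x_0)$, $P_0$ broadcasts the sign of $a_w(y)$ (with $0$ counted as positive), and they accept if the two bits agree. Its acceptance probability is $\frac12+\frac12\E|a_w(y)|$ under the generator, and at most $\frac12+\frac12|\E w|$ on a uniform input.

Now choose $w$ uniformly at random. Then $\E_w|\E w|\leq2^{-\ell/2}$. For $L(y)\neq\emptyset$, Khintchine's inequality gives
\[
\E_w|a_w(y)|\geq\Big(\frac13\sum_{x_0}\mu_y(x_0)^2\Big)^{1/2}\geq(3|L(y)|)^{-1/2}.
\]
Therefore
\[
2\eps\geq\frac14\,(3\cdot2^{r+1})^{-1/2}-2^{-\ell/2}\geq\frac{2^{-r/2}}{10}-2^{-\ell/2}.
\]
Thus $2^{-r/2}\leq30\max\{\eps,2^{-\ell/2}\}$, and the second bound follows.
\end{proof}

\section{Proof of Theorem \ref{t:ap}}
\label{s:ap}

We work in a more general setting. Let $T_0,\ldots,T_k$ be actions of $G$ on a finite set $\Omega$ that commute with one another, and write $T_i^d$ for the permutation by which $d$ acts. For a multiset $D\subset G$ and functions $g_i$ on $\Omega$, let
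\[
\Lambda_D(g_0,\ldots,g_k)=\E_{d\in D}\ \E_{\omega\in\Omega}\ \prod_{i=0}^kg_i(T_i^d\omega).
\]
Progressions are the case $\Omega=G$, $T_i^d\omega=\omega+id$.

\begin{proposition}
\label{p:act}
Let $0<\delta<1$ and $D=S_1+\cdots+S_k$, where $\beta(S_j)\leq(\delta/5)^{2^{k-j}}$. Then
\[
|\Lambda_D(g_0,\ldots,g_k)-\Lambda_G(g_0,\ldots,g_k)|\leq2\delta^{2/(k+1)}\prod_{i=0}^k\|g_i\|_{k+1}.
\]
\end{proposition}

\begin{proof}
For $\omega\in\Omega$ define functions on $G^{k+1}$ by
\[
f_i^\omega(x)=g_i\big(T_i^{x_0+\cdots+x_k}\,T_0^{-x_0}\cdots T_k^{-x_k}\,\omega\big).
\]
The actions commute, so $x_i$ cancels and $f_i^\omega$ does not depend on it. For fixed $x$, the map $T_0^{-x_0}\cdots T_k^{-x_k}$ permutes $\Omega$. Hence
\[
\E_\omega\prod_if_i^\omega(x)=\E_\omega\prod_ig_i\big(T_i^{x_0+\cdots+x_k}\omega\big)
\qquad\text{and}\qquad
\E_\omega\|f_i^\omega\|_{k+1}^{k+1}=\|g_i\|_{k+1}^{k+1}.
\]
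Take $\Pi_j=\Pi_{S_j}$. These families satisfy (\ref{e:hyp}) by Claim \ref{c:basic}(iii). The sum $x_0+\cdots+x_k$ is a uniform element of the multiset $D$ under $X_k^0$, and a uniform element of $G$ under the uniform measure. Therefore
\[
\Lambda_D(g_0,\ldots,g_k)-\Lambda_G(g_0,\ldots,g_k)=\E_\omega B_k^0(f_0^\omega,\ldots,f_k^\omega).
\]
Apply (\ref{e:lp}) for each $\omega$, and then H\"older's inequality in $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ap}]
(i) Let $\delta=(\eps/2)^{(k+1)/2}$, and choose the sets $S_j$ by Proposition \ref{p:exist}(i). By Proposition \ref{p:act}, their sum $D$ satisfies (\ref{e:ae}). Its size is at most
\[
(5\log4n)^k\prod_{j=1}^k(5/\delta)^{2^{k-j+1}}\leq(5\log4n)^k(5/\delta)^{2^{k+1}}\leq(5\log4n)^k(10/\eps)^{(k+1)2^k}.
\]

(ii) Suppose that $|D|<\binom{\ell+k-1}{k}$. Then some nonzero homogeneous polynomial $P$ of degree $k$ on $\F_p^\ell$ vanishes on $D$. The coefficient of $t^k$ in $P(x+td)$ is $P(d)$, so taking the $k$-th finite difference in $t$ gives
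\[
\sum_{i=0}^k(-1)^{k-i}\binom kiP(x+id)=k!\,P(d).
\]
Write $e(t)=\exp(2\pi\sqrt{-1}\,t/p)$. For $a\in\F_p\setminus\{0\}$, let $g_i=e\big(a(-1)^{k-i}\binom kiP\big)$. These functions have modulus $1$, and
\[
\Lambda_D(g_0,\ldots,g_k)=1,\qquad\Lambda_G(g_0,\ldots,g_k)=\E_{d\in G}e(a\,k!\,P(d)).
\]
Since $k<p$, we have $k!\neq0$ in $\F_p$, and $\Pr[P(d)=0]\leq k/p$ by the Schwartz--Zippel lemma. The average of $\Lambda_G$ over $a\neq0$ is thus
\[
\frac{p\Pr[P(d)=0]-1}{p-1}\leq\frac{k-1}{p-1}.
\]
For some $a$, therefore, $|\Lambda_D-\Lambda_G|\geq\frac{p-k}{p-1}>\eps$.
\end{proof}

Proposition \ref{p:act} also covers arbitrary linear patterns. Let $\Gamma$ be a finite abelian group, and let $G\leq\Gamma^{k+1}$ be the solution group of a homogeneous linear system. Take $\Omega=\Gamma$ and $T_i^d\omega=\omega+d_i$. If the system is translation invariant, then $\Lambda_G$ is the normalized count of its solutions, and the translates of $O_{k,\eps}(\log^k|\Gamma|)$ fixed solutions suffice to estimate it.

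A further special case extends Theorem \ref{t:nof}(i) to any fixed number $h>k$ of inputs. In a \emph{$k$-collusion protocol} on $h$ inputs, each broadcast bit depends on the transcript so far and on $k$ of the inputs, which the transcript selects.

\begin{corollary}
\label{c:coll}
Fix $h>k\geq1$, and let $2^\ell\geq h$. There is an explicit generator with seed length $k\ell+O_{k,h}(c+\log(\ell/\eps))$ that $\eps$-fools all $c$-bit $k$-collusion protocols on $h$ inputs of $\ell$ bits.
\end{corollary}

\begin{proof}
Let $G=\F_{2^\ell}^h$, and let $\Omega\subset G$ be a Reed--Solomon code of dimension $k$. For a set $I$ of $k$ coordinates, let $\rho_I(d)$ be the unique codeword that agrees with $d$ on $I$. The formulas $T_I^d\omega=\omega+\rho_I(d)$ define $\binom hk$ commuting actions of $G$ on $\Omega$.

The inputs that produce a given transcript have an indicator function of the form $\prod_If_I(x_I)$. With $g_I(\omega)=f_I(\omega_I)$, its value at $x=\omega+d$ is $\prod_Ig_I(T_I^d\omega)$. The generator outputs $\omega+d$, where $\omega\in\Omega$ is uniform and $d$ is drawn from a sum of $\binom hk-1$ small-bias sets. By Proposition \ref{p:act}, biases of size $(\eps2^{-c})^{O_{k,h}(1)}$ make the error at most $\eps2^{-c}$ per transcript. Naor and Naor \cite{NN} sample a set of bias $\lambda$ in $\F_2^{h\ell}$ explicitly with $O(\log(h\ell/\lambda))$ bits, which gives the stated seed length.
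\end{proof}

\section{Concluding Remarks}
\label{s:con}

We have shown that $k$ expanding summands make a sum complex an accurate sampler for all cylinder products. For fixed $k$, this yields explicit multiparty generators of optimal seed length and arithmetic expanders of polylogarithmic size, which are optimal over $\F_p^\ell$ for fixed $p>k$. The following questions are not answered by our method.

\begin{itemize}
\item
The lower bound in Theorem \ref{t:ap}(ii) uses the abundance of polynomials on $\F_p^\ell$. Does a cyclic group of prime order $n$ have $(k,\eps)$-arithmetic expanders of size $O_{k,\eps}(\log n)$?

\item
Our sets $D$ are sumsets, and the proof says nothing about independent random differences. Determining how many of those are needed remains open. The question is closely tied to the length of locally decodable codes \cite{BDG,BC}.

\item
Theorem \ref{t:nof}(i) is nontrivial only for $k\leq\log_2\ell$. Replacing its factor $2^k$ by $2^{o(k)}$ would give an explicit lower bound for a super-logarithmic number of players, because no short protocol can recognize the image of the generator. For the narrower class of polynomials over $\F_2$, generators with polynomial dependence on the degree were recently obtained in \cite{CHLLTV}. Is there an analogous improvement for cylinder products?
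\end{itemize}

\end{document}
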